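\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{\indent Theorem}[section]
\newtheorem{Prop}[Thm]{\indent Proposition}
\newtheorem{Lem}[Thm]{\indent Lemma}
\newtheorem{Cor}[Thm]{\indent Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{\indent Definition}
\newtheorem{Rem}[Thm]{\indent Remark}
\newtheorem{Ass}[Thm]{\indent Assumption}
\newenvironment{Proof}{{\it Proof.}\quad}{\hfill{\bf q.e.d.}\par\medskip}
\newenvironment{Proofof}[1]{{\it Proof of #1.}\quad}{\hfill{\bf q.e.d.}\par\medskip}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BU}{\mathbb{U}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CG}{\mathcal{G}}
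\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\FH}{\mathfrak{H}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Xp}{\widetilde{X}}
\newcommand{\Ep}{\widetilde{E}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\longto}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title{Kummer extensions, Eisenstein symbols and Beilinson's Hodge
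conjecture for Hilbert--Blumenthal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be a Hilbert--Blumenthal variety of dimension $d \ge 2$,
with universal Abelian scheme $A$. We prove Beilinson's Hodge conjecture, and
its $\ell$-adic analogue, for all higher Chow groups $CH^r(\,\cdot\,,q)$,
$q \ge 1$, of $X$ and of the fibre powers of $A$. To do so, we construct an
Eisenstein symbol over any totally real field, in all parallel weights and in
all degrees from $d$ to $2d-1$. Apart from the residue theorem, the only
obstruction to prescribing its residues is a Kummer--Chern--Eisenstein
extension. \\

\noindent Keywords: higher Chow groups, Beilinson--Hodge conjecture,
Hilbert--Blumenthal varieties, Eisenstein symbol, Kummer extensions.
\end{abstract}

\noindent {\footnotesize Math.\ Subj.\ Class.\ (2020) numbers: 14F42
(11F41, 14C25, 14C30, 14G35, 19E15).}

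\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Our purpose is to prove Beilinson's version of the Hodge and Tate conjectures
for the higher Chow groups of Hilbert--Blumenthal varieties, and of the
Kuga--Sato families over them. \\

Let $Y$ be a smooth variety over $\overline{\BQ} \subset \BC$. The conjecture
\cite{B1}, in the form given to it by Jannsen \cite[\S 5]{J}, predicts that
\[
H^n_\CM \bigl( Y,\BQ(r) \bigr) = CH^r(Y,2r-n)_\BQ \longto
\Hom_{MHS} \bigl( \BQ(0), H^n(Y(\BC),\BQ(r)) \bigr)
\]
is surjective, and that the same motivic classes span the Tate classes in
$\ell$-adic cohomology. For $n = 2r$, these are the classical conjectures,
about which we prove nothing. For $n < 2r$, the statement concerns classes with
poles at infinity. It would follow from the Hodge conjecture together with the
injectivity of higher Abel--Jacobi maps (see \cite{dJL} for the Hodge version),
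and few cases are known. For $n = r$, they include semi-Abelian varieties and
products of curves \cite{AK1,AK2}, and, for $n=r=2$, the Hodge version for
rational varieties \cite{Ch}. For modular curves and their Kuga--Sato families,
the required classes are provided by modular units and by Beilinson's
\emph{Eisenstein symbol} \cite{B2}. \\

We replace $\BQ$ by a totally real field $F$ of degree $d \ge 2$. Let $X$ be a
Hilbert--Blumenthal variety for $F$, and $A$ the universal Abelian scheme. Our
main result (Theorem~\ref{Main}) states that \emph{both conjectures hold for
$X$ and for all fibre powers of $A$, whenever $n < 2r$.} The classes to be
lifted belong to Harder's Eisenstein cohomology \cite{H}, which occupies the
degrees $d, \ldots, 2d-1$ on $X$. Products of units are of no use here, since
all units on $X$ are constant. \\

Let us describe the closest earlier work. The motivic polylogarithm of an
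Abelian scheme \cite{K1,KR} gives classes in the top degree $2d-1$; their
residues were computed by Kings \cite{K2} and Blotti\`ere \cite{Bl}. The idea
of lowering the degree by working equivariantly under the units of $F$ is due
to Nekov\'a\v{r} and Scholl \cite{NS} and to Graf \cite{Gr}; see also
\cite{BKL}. Graf shows that for non-trivial coefficients, the resulting
\emph{topological} classes span Eisenstein cohomology. Equivariant
constructions in motivic cohomology were made by Sharifi and Venkatesh
\cite{SV} for $\GL_2(\BZ)$, and extended by Xu \cite{X}. To our knowledge, the
conjecture has remained open in the degrees below $2d-1$, even for $K_2$ of
Hilbert--Blumenthal surfaces. \\

With constant coefficients, pulling back the polylogarithm along non-zero
torsion sections misses part of Eisenstein cohomology in every degree. We
settle the fate of this part using an idea of Wildeshaus \cite{W}. In his
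interpretation of a construction of Caspar \cite{Cs}, the loops in the
exceptional divisor of a surface define an extension of motives. Pairing it
with the Chern class of a line bundle gives a Kummer extension, which is the
holonomy of the bundle along the loop. We use this mechanism twice. In degree
$2d-2$, it shows that the missing classes are neither Hodge nor Tate classes.
In lower degrees, the obstruction to lifting them turns out to be a sum of
\emph{products} of such Kummer classes, and hence vanishes over
$\overline{\BQ}$. \\

Section~\ref{1} collects known facts on the boundary of $X$, and defines the
residue maps. Section~\ref{2} gives the Kummer--Chern--Eisenstein obstruction
(Proposition~\ref{2C}). The extension behind it was determined in
realizations, for all $d$, by Davidescu and Scholl \cite{DS}; we include the
short argument that we need. \\

In Section~\ref{3}, we construct the Eisenstein symbol. We let a solvable group
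act on a power of $A$, which allows us to treat all weights at once without the
logarithm sheaf. Section~\ref{4} computes the residues (Theorem~\ref{4A}), by
a variant of the transgression method of Nori \cite{N} and of Bergeron,
Charollois and Garc\'ia \cite{BCG}. In Section~\ref{5}, we relate the cycles on
the boundary to an equivariant Euler class (Proposition~\ref{5B}), and obtain
the missing classes. \\

Section~\ref{6} contains the main result. In Section~\ref{7}, we deduce that
holomorphic Eisenstein series are logarithmic derivatives of Milnor symbols,
and we determine the extension of \cite{W} for Hilbert--Blumenthal surfaces of
sufficiently high level. \\

{\bf Notations and conventions}: $k := \overline{\BQ} \subset \BC$. For a
variety $Y$ over $k$, we write $H^n(Y)$ for the rational cohomology of
$Y(\BC)$. In topological computations, Tate twists are trivialized by powers of
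$2\pi\sqrt{-1}$. The symbol $\pm$ denotes a sign depending only on dimensions
and degrees. The ring of integers of $F$ is $\CO$, the letter $\sigma$ runs
through the real embeddings of $F$, and $N$ is the norm on
$F_\BR := F \otimes \BR$. For a lattice $M \subset F$, we let $N(M)$ be the
generalized index $[\CO:M]$. Put
\[
T := \{ y \in F_\BR \, , \; y \gg 0 \, , \; N(y) = 1 \} \; , \qquad
\BU := \CO^* \otimes_\BZ \BQ \; .
\]
We fix an isomorphism $\det: \Wedge^{d-1} \BU \to \BQ$. For a group $V$ of
totally positive units of finite index, $\vol(V)$ is the absolute value of
$\det$ on a basis of $V$.

\section{Cohomology of the boundary}
\label{1}

Fix an $\CO$-lattice $\Lambda \subset F^2$, and a congruence sub-group $\Gamma$
of $\SL_2(F)$ which stabilizes $\Lambda$ and acts trivially on
$\Lambda / \nu_0 \Lambda$ for some integer $\nu_0 \ge 3$. There is a smooth
quasi-projective variety $X$ over $k$, and a projective Abelian scheme
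$A \to X$ with an action of $\CO$, such that
\[
X(\BC) = \Gamma \backslash \FH^d \; , \qquad
A(\BC) = \Gamma \backslash \bigl( \FH^d \times F_\BR^2 / \Lambda \bigr)
\]
\cite{R}. The complex coordinates on the fibre over $\tau$ are
$v_1 - \tau v_2 \in \BC^d$. Accordingly, the Lie algebra $E$ of $A$ is a direct
sum of line bundles $L_\sigma$, with $\CO$ acting on $L_\sigma$ through
$\sigma$. We write $A^m$ for the $m$-th fibre power, so that $A^0 = X$. Until
Theorem~\ref{Main}, we impose the following condition. By \cite{Cv}, it can be
achieved by shrinking $\Gamma$.

\begin{Ass} \label{1A}
All units congruent to $1$ modulo $\nu_0$ are totally positive.
\end{Ass}

Let $\CC := \Gamma \backslash \BP^1(F)$ be the set of cusps. For each
$c \in \CC$, choose an element of $\SL_2(F)$ moving $c$ to $\infty$. When
working at $c$, we replace $\Gamma$ and $\Lambda$ by their transforms under this
element. Define fractional ideals by
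$\Fa_c \times 0 = \Lambda \cap (F \times 0)$ and $\Fb_c = pr_2(\Lambda)$. The
stabilizer $\Gamma_c$ of the cusp is a co-compact lattice in
\[
P_0 := \left\{ \begin{pmatrix} 1 & \alpha \\ 0 & 1 \end{pmatrix}
\begin{pmatrix} y & 0 \\ 0 & y^{-1} \end{pmatrix} , \;
\alpha \in F_\BR \, , \; y \in T \right\} \; .
\]
It is an extension of a group of units $V_c \subset T$ by a lattice
$M_c \subset F$. The space $X(\BC)$ is the interior of a compact manifold, whose
boundary components are the $\partial_c := \Gamma_c \backslash P_0$. \\

The group $\Gamma$ is Zariski dense in $\SL_2(\BC)^d$. Hence the
representations $\bigotimes_\sigma \Sym^{\kappa_\sigma} \BC^2$ define
irreducible, self-dual local systems on $X(\BC)$. If all $\kappa_\sigma$ are
equal to $\kappa$, we call the local system \emph{parallel}, and denote it by
$\CW_\kappa$. The following is well known \cite{H}.

\begin{Lem} \label{1B}
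Let $\CW$ be one of these local systems. \\[0.1cm]
(i)~If $\CW$ is not parallel, then $H^*(\partial_c,\CW) = 0$. \\[0.1cm]
(ii)~For $0 \le j \le d-1$, we have
$H^{d+j}(\partial_c,\CW_\kappa) = H^j(V_c,\BC) \otimes H^d(M_c,\CW_\kappa)$.
The second factor is the line of co-invariants of $\CW_\kappa$ under $M_c$.
\end{Lem}

\begin{Proof}
The cohomology of $M_c$ equals that of the Lie algebra $M_c \otimes \BC$. It is
therefore a tensor product over $\sigma$. Each factor has one line in degree
$0$ and one in degree $1$, on which $V_c$ acts by $\sigma^{\kappa_\sigma}$ and
$\sigma^{-\kappa_\sigma-2}$, respectively. Non-trivial characters of $V_c$ have
no cohomology. By Dirichlet's theorem, $\prod_\sigma \sigma^{e_\sigma}$ is
trivial if and only if all $e_\sigma$ are equal. Now apply the
Hochschild--Serre spectral sequence.
\end{Proof}

Denote by $\CR^q(A^m)$ the $q$-th higher direct image of $\BC$ under
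$A^m \to X$. Multiplication by $2$ acts on it by $2^q$. Hence the Leray
spectral sequence degenerates, and the eigenspaces of $[2]^*$ give a
decomposition
\begin{equation} \label{Leray}
H^n(A^m) \otimes \BC = \bigoplus_{p+q=n} H^p \bigl( X(\BC), \CR^q(A^m) \bigr) \; .
\end{equation}

Fix $\kappa \ge 0$, and put
\[
w := d(\kappa+1) = \dim A^\kappa \; .
\]
Over $\partial_c$, the family $A^\kappa(\BC)$ contains a bundle of real sub-tori
with fibre $(F_\BR/\Fa_c \times 0)^\kappa$. Call its total space $Y_c$. It is
fibred over the torus $V_c \backslash T$, and the fibre
$F_\BR/M_c \times (F_\BR/\Fa_c)^\kappa$ is oriented and of dimension $w$.

\begin{Def} \label{1C}
Let $0 \le j \le d-1$. The \emph{residue}
\[
\res_c : H^{w+j}(A^\kappa) \longto H^j(V_c \backslash T)
= \Hom \bigl( \Wedge^j \BU, \BQ \bigr)
\]
is restriction to $Y_c$, followed by integration along the fibre, and divided
by $N(M_c)$.
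\end{Def}

With this normalization, residues do not change under pull-back to a smaller
group $\Gamma$.

\begin{Lem} \label{1D}
The local system $\CW_\kappa$ occurs exactly once in $\CR^{d\kappa}(A^\kappa)$.
The map $\res_c \otimes \BC$ is the composition of the projection to
$H^{d+j}(X(\BC),\CW_\kappa)$, of the restriction to
$H^{d+j}(\partial_c,\CW_\kappa)$, and of an isomorphism.
\end{Lem}

\begin{Proof}
We have $\res_c \circ [2]^* = 2^{d\kappa} \res_c$, so only $q = d\kappa$
contributes in (\ref{Leray}). In the homology of a fibre of $A^\kappa$, the
weight space of weight $(\kappa,\ldots,\kappa)$ is a line, spanned by the class
of our sub-torus. This class is a highest weight vector. Thus $\CW_\kappa$ has
multiplicity one, and integration over the sub-torus kills the other
constituents and identifies the co-invariants of $\CW_\kappa$ with $\BC$. We
conclude by Lemma~\ref{1B}~(ii).
\end{Proof}

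For $\kappa = 0$, we need a second description. Choose a smooth projective
toroidal compactification $\Xp$ of $X$ over $k$ \cite{AMRT,R}. If the fans are
fine enough, it has the following properties.
\begin{enumerate}
\item[(T1)] The boundary $D = \coprod_c D_c$ is a divisor with normal crossings,
whose irreducible components are smooth complete toric varieties.
\item[(T2)] $D_c$ has a neighbourhood $\CN_c$ in $\Xp(\BC)$ such that
$\CN_c - D_c \cong \partial_c \times \BR$. The covering of this space with group
$V_c$ extends to an unramified covering of $\CN_c$.
\item[(T3)] The $L_\sigma$ have canonical extensions to $\Xp$, denoted by the
same symbols. On $\CN_c$, the bundle $L_\sigma$ is the flat bundle associated to
the character $\sigma$ of $V_c$.
\end{enumerate}
For $0 \le i \le d-1$, property (T2) gives maps
\[
\rho_c : H^{2d-1-i}(X) \stackrel{\partial}{\longto} H^{2d-i}_{D_c}(\Xp)
= H_i(D_c) \stackrel{\beta_c}{\longto} H_i(V_c,\BQ) = \Wedge^i \BU \; .
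\]
Up to sign, $\rho_c(\omega)$ is the Poincar\'e dual of the restriction of
$\omega$ to $\partial_c$, pushed forward to $V_c \backslash T$. Therefore, for
$i+j = d-1$ and $u' \in \Wedge^j \BU$,
\begin{equation} \label{rho}
\res_c(\omega)(u') =
\pm \frac{\det \bigl( u' \wedge \rho_c(\omega) \bigr)}{N(M_c) \vol(V_c)} \; .
\end{equation}
In particular, $\res_c$ and $\rho_c$ determine each other. We define the
\emph{degree} of $\omega$ as
\[
\deg \omega := \sum_c \rho_c(\omega) \in \Wedge^i \BU \; .
\]

\section{The Kummer--Chern--Eisenstein obstruction}
\label{2}

We treat the two conjectures simultaneously. In the Hodge setting, put
$R := \BQ$, and call a class in $H^n(Y,R(r))$ \emph{invariant} if it defines a
morphism of mixed Hodge structures from $\BQ(0)$. In the $\ell$-adic setting,
put $R := \BQ_\ell$, choose a model of $Y$ over a number field, and call a class
\emph{invariant} if it is fixed by an open sub-group of the Galois group. In
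both cases, we identify $H^n(Y,R(r))$ with $H^n(Y) \otimes R$.

\begin{Def} \label{2A}
Let $\Inv^n(Y) \subset H^n(Y) \otimes R$ be the sum, over all $r > n/2$, of the
spaces of invariant classes in $H^n(Y,R(r))$. Let
$\Mot^n(Y) \subset \Inv^n(Y)$ be the $R$-span of the images of the
$H^n_\CM(Y,\BQ(r))$, $r > n/2$.
\end{Def}

The sum is direct, since its terms have different weights. Our aim is thus to
show that $\Mot^n(A^m) = \Inv^n(A^m)$.

\begin{Lem} \label{2B}
Restriction to the part of $A^m(\BC)$ lying over $\coprod_c \partial_c$ is
injective on $\Inv^n(A^m)$.
\end{Lem}

\begin{Proof}
The kernel of the restriction is the image of $H^n_c(A^m) \otimes R$, whose
weights are at most $n$. The weights of $\Inv^n(A^m)$ are greater than $n$.
\end{Proof}

\begin{Prop} \label{2C}
Let $i \in \{ 0,1 \}$. Then every $\omega \in \Inv^{2d-1-i}(X)$ is of degree zero.
\end{Prop}

\begin{Proof}
For $i=0$, this is Stokes' theorem. Let $i=1$. We follow
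\cite[Sect.~7]{W}. By (T1), $H^1(D)$ is the cohomology of the dual complex of
$D$, hence pure of weight zero. The boundary map
\[
\partial : H^{2d-2} \bigl( X,R(r) \bigr) \longto H_1(D,R)(r-d)
\]
therefore kills invariant classes unless $r=d$. So let
$\omega \in H^{2d-2}(X,R(d))$ be invariant. Cup product with $\omega$ is a
morphism
\[
\lambda : H^2 \bigl( \Xp,D;R(1) \bigr) = H^2_c \bigl( X,R(1) \bigr) \longto R(1)
\]
of Hodge structures, or of Galois modules over a large number field $K$. Its
composition with the map from $H^1(D,R(1))$ is evaluation on
$\pm \partial \omega$.

Fix $\sigma$. By (T1) and (T3), the bundle $L_\sigma$ is trivial on each
component of $D$. Its restriction to $D$ is the image of the holonomy
\[
h \in \Hom \bigl( H_1(D,\BZ), k^* \bigr) = H^1(D,\BZ) \otimes k^*
\]
in $H^1(D,\BG_m)$, and $h = (\sigma \circ \sum_c \beta_c)^{\pm 1}$. Consequently,
$c_1(L_\sigma)$ vanishes in $H^2(D,R(1))$. In absolute Hodge cohomology, or
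continuous \'etale cohomology, the Chern class of $L_\sigma|_D$ is the image of
$h$ under the Kummer map
\[
H^1(D,\BZ) \otimes K^* \longto \Ext^1 \bigl( R(0), H^1(D,R(1)) \bigr) \; .
\]
Now pull back the exact sequence
\[
H^1 \bigl( D,R(1) \bigr) \longto H^2 \bigl( \Xp,D;R(1) \bigr) \longto
H^2 \bigl( \Xp,R(1) \bigr) \longto H^2 \bigl( D,R(1) \bigr)
\]
along $c_1(L_\sigma)$. We get an extension of $R(0)$ by a quotient of
$H^1(D,R(1))$. By the comparison of edge maps with extension classes
\cite[\S 9]{J}, its class is, up to sign, the image of the Chern class just
computed. Its push-out along $\lambda$ is therefore the Kummer extension of
$\sigma(\deg \omega)^{\pm 1}$.

This push-out is split, because $\lambda$ is defined on all of
$H^2(\Xp,D;R(1))$. But the Kummer map is injective on
$\sigma(\CO^*) \otimes R$, in both settings. Hence $\deg \omega = 0$.
\end{Proof}

\section{Construction of the Eisenstein symbol}
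\label{3}

We need motivic cohomology which is equivariant under a discrete group. Choose
a $K$-injective resolution $C$ of the motivic complex $\BQ(r)$ on the Nisnevich
site of smooth $k$-schemes \cite{MVW}. Then $Y \mapsto C(Y)$ is a functor to
complexes, which computes $H^*_\CM(Y,\BQ(r))$. Betti cohomology is computed by a
complex of the same kind, and the products and the cycle map are induced by
morphisms of complexes of sheaves (see \cite{CD}). For $Z \subset Y$ closed, let
$C_Z(Y)$ be the homotopy fibre of $C(Y) \to C(Y-Z)$.

Let $\Pi$ be a group with a finite classifying complex $B\Pi$. If $\Pi$ acts on
the pair $(Y,Z)$, define
\[
H^n_\Pi(Y,r) := H^n \bigl( \Pi, C(Y) \bigr) \; , \qquad
H^n_{\Pi,Z}(Y,r) := H^n \bigl( \Pi, C_Z(Y) \bigr) \; .
\]
These groups have localization and Mayer--Vietoris sequences, products, and a
cycle map to the cohomology of the Borel construction of $Y(\BC)$. Computing
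with a finite free resolution of the trivial $\Pi$-module, we obtain the
following from the corresponding non-equivariant facts.
\begin{enumerate}
\item[(E1)] An equivariant morphism inducing isomorphisms on $H^*_\CM$ induces
isomorphisms on $H^*_\Pi$.
\item[(E2)] If $\Pi$ acts trivially, then
$H^*_\Pi(Y,r) = H^*_\CM(Y,\BQ(r)) \otimes H^*(\Pi,\BQ)$.
\item[(E3)] If $Z$ has codimension greater than $r$, then $H^*_{\Pi,Z}(Y,r) = 0$.
Suppose that $Z$ has pure codimension $r$, and that $\Pi$ preserves its
irreducible components. Then $H^n_{\Pi,Z}(Y,r) = 0$ for $n < 2r$, and the classes
of the components form a basis of $H^{2r}_{\Pi,Z}(Y,r)$.
\end{enumerate}

Let $\CS$ be the space of $\Gamma$-invariant functions
$\varphi : F^2/\Lambda \to \BQ$ with finite support. Let $\CS^0$ be the
sub-space of functions whose values add up to zero. Fix $\varphi \in \CS^0$, and
a multiple $\nu$ of $\nu_0$ such that $\varphi$ is supported in
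$\nu^{-1}\Lambda/\Lambda$. Assume first that $\Gamma$ acts trivially on
$\nu^{-1}\Lambda/\Lambda$, so that $A[\nu]$ is a union of sections.

Let $U$ be the group of units congruent to $1$ modulo $\nu$. Consider the Abelian
scheme $G := A^\kappa \times_X A$, of relative dimension $w$, and the group
\[
\Pi := \left\{ \begin{pmatrix} 1_\kappa & \mu \\ 0 & \varepsilon \end{pmatrix} , \;
\mu \in (\nu\CO)^\kappa \, , \; \varepsilon \in U \right\} \; ,
\]
acting on $G$ by $(b,a) \mapsto (b + \mu a, \varepsilon a)$. It is a co-compact
lattice in the contractible group $\Pi_\BR$ of such matrices with
$\mu \in F_\BR^\kappa$ and $\varepsilon \in T$. We take
$B\Pi = \Pi \backslash \Pi_\BR$. The reason for this choice of $\Pi$ is that it
fixes point-wise both $A^\kappa \times 0$ and the finite group of sections
\[
Z := 0 \times A[\nu] \; .
\]
We consider $\varphi$ as a function on $Z$, and denote its support by $S$.

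\begin{Prop} \label{3A}
There is a unique class $\pol_\varphi \in H^{2w-1}_\Pi(G-S,w)$ whose boundary is
$\varphi$, and whose translates under $Z$ add up to zero on $G-Z$.
\end{Prop}

\begin{Proof}
The relative Chow motive of $G$ is a direct sum of motives on which $[\nu]^*$
acts by powers of $\nu$ \cite[Thm.~3.1]{DM}. Hence $[\nu]^*$ is bijective on
$H^*_\CM(G,\BQ(w))$, and by (E1), on $H^*_\Pi(G,w)$. Translations by $Z$ commute
with $\Pi$, and do not change the morphism $[\nu]$. They therefore act trivially
on $H^*_\Pi(G,w)$. By (E3), there is an exact sequence of $\BQ[Z]$-modules
\[
0 \longto H^{2w-1}_\Pi(G,w) \longto H^{2w-1}_\Pi(G-Z,w) \longto \BQ[Z]
\longto H^{2w}_\Pi(G,w) \; .
\]
The middle arrow is thus an isomorphism on the parts killed by the sum of all
translations. This gives a unique class on $G-Z$. By (E3) again, it extends
uniquely to $G-S$.
\end{Proof}

Suppose that $\varphi(0) = 0$. Then $A^\kappa \times 0$ is disjoint from $S$. By
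(E2), the restriction of $\pol_\varphi$ to it is an element of
$H^*_\CM(A^\kappa,\BQ(w)) \otimes H^*(\Pi,\BQ)$ of degree $2w-1$. Any
$u \in \Wedge^i \BU$ defines a linear form on $H^{d\kappa+i}(\Pi,\BQ)$: integrate
along the fibre of $B\Pi \to U \backslash T$, divide by $\nu^{d\kappa}$, and
evaluate on $u$.

\begin{Def} \label{3B}
Let $\varphi \in \CS^0$ with $\varphi(0)=0$, let $i+j=d-1$, and
$u \in \Wedge^i \BU$. The \emph{Eisenstein symbol}
\[
\Eis^\kappa(\varphi,u) \in H^{w+j}_\CM \bigl( A^\kappa,\BQ(w) \bigr)
\]
is the image of the restriction of $\pol_\varphi$ under this linear form.
\end{Def}

If $\Gamma$ does not act trivially on $\nu^{-1}\Lambda/\Lambda$, we perform the
construction for the kernel $\Gamma'$ of the action. We then take the trace, and
divide by $[\Gamma:\Gamma']$.

\section{The residues of the Eisenstein symbol}
\label{4}

For $\varphi \in \CS$ and a cusp $c$, define a function on $F/\Fb_c$, and its zeta
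function, by
\[
\varphi_c(a) := \sum_{v_1 \in F/\Fa_c} \varphi(v_1,a) \; , \qquad
\zeta(\varphi_c,s) := \frac{1}{\vol(V)}
\sum_{a \gg 0 \bmod V} \varphi_c(a) N(a)^{-s} \; .
\]
Here, $a$ runs through $F$, and $V$ is any group of totally positive units of
finite index preserving $\varphi_c$. The series is independent of $V$, and
continues holomorphically to $s \ne 1$. Put
\[
\zeta_c(\varphi) := N(\Fa_c)^{-1} N(\Fb_c)^{-\kappa} \,
\zeta(\varphi_c,-1-\kappa) \; .
\]

\begin{Thm} \label{4A}
In the situation of Definition~\ref{3B}, we have
\[
\res_c \bigl( \Eis^\kappa(\varphi,u) \bigr)(u') =
\pm \, \zeta_c(\varphi) \det(u' \wedge u)
\]
for all $c \in \CC$ and $u' \in \Wedge^j \BU$.
\end{Thm}

The right hand side depends only on $\Lambda$ and $\varphi$, written in the
coordinates at $c$. Both are invariant under $\Gamma$. Hence the formula for
$\Gamma'$ implies the one for $\Gamma$, and we assume that $\Gamma = \Gamma'$. \\

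To prepare the proof, we represent $\pol_\varphi$ by a differential form. The
group $P := P_0 \times \Pi_\BR$ acts linearly on
\[
\BV := (F_\BR^2)^\kappa \times F_\BR^2 \; .
\]
We write elements of $\BV$ as $x = (x',x'')$, with lower indices $1,2$ for the
two coordinates of $F_\BR^2$. The Borel construction of $G(\BC)$, restricted to
$\partial_c \times B\Pi$, is the compact torus bundle
\[
\CG := (\Gamma_c \times \Pi) \backslash
\bigl( P \times \BV/\Lambda^{\kappa+1} \bigr) \; .
\]
Put $\tilde{\varphi}(v) := \varphi(v'')$ for $v \in \Lambda^\kappa \times F^2$,
and $\tilde{\varphi}(v) := 0$ for all other $v \in \BV$. Choose a form $\Phi$ on
$\BV$ of top degree $2w$ and of integral $1$, with compact support in
\[
\Omega := \{ x \in \BV \, , \; x''_2 \gg 0 \} \; .
\]
For $v \in \BV$, define
\[
f_v : \BR_{>0} \times P \times \BV \longto \BV \; , \quad
(t,p,x) \longmapsto t \, p^{-1}(v-x) \; .
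\]
The locally finite sum $\Psi := \sum_v \tilde{\varphi}(v) f_v^* \Phi$ descends to
a closed form on $\BR_{>0} \times \CG$. Write
$\Psi = \Psi_t + \frac{dt}{t} \wedge \psi_t$, for forms $\Psi_t$ and $\psi_t$ on
$\CG$.

\begin{Lem} \label{4B}
The forms $\Psi_t$ and $\psi_t$, and all their derivatives, are $O(t^e)$ for every
$e$ as $t \to 0$. The integral
\[
\eta := \int_0^\infty \psi_t \, \frac{dt}{t}
\]
is a closed form on $\CG - S$, and represents the realization of
$\pm \pol_\varphi$.
\end{Lem}

\begin{Proof}
Locally, the coefficients of our forms and their derivatives are finite sums of
terms $t^a \sum_v \tilde{\varphi}(v) g(p,t(v-x))$, where $g$ is smooth and
compactly supported in the second variable. Apply Poisson summation. The term of
frequency zero vanishes since $\varphi \in \CS^0$, and the sum of the others
decays faster than any power of $t$. On compact sub-sets of $\CG - S$, both forms
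vanish for large $t$. So $\eta$ is smooth there. It is closed since
$d\psi_t = t \, \partial \Psi_t / \partial t$.

Near the section of $S$ given by $x = v$, all terms but the one indexed by $v$ add
up to a form which is smooth and closed across the section. The map $f_v$
identifies the product of $\BR_{>0}$ and a sphere around $v$ with $\BV - 0$. Hence
the remaining term has integral $\pm \tilde{\varphi}(v)$ over that sphere. The
boundary of $\eta$ is thus $\pm \varphi$. The translates of $\eta$ under $Z$ add up
to zero, because those of $\varphi$ do. These two properties characterize a
cohomology class on $\CG - S$, by the proof of Proposition~\ref{3A}.
\end{Proof}

Let $\iota : Y_c \times B\Pi \to \CG$ be induced by $b \mapsto (b,0)$. Only terms
with $v''_2 \gg 0$ contribute to $\iota^* \Psi$, and these $v''_2$ are non-zero
elements of a lattice. Hence $\iota^* \psi_t = 0$ for large $t$, and
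\[
\eta_0 := \int_0^\infty \iota^* \psi_t \, \frac{dt}{t}
\]
is a closed form on $Y_c \times B\Pi$ for \emph{any} $\varphi \in \CS^0$. If
$\varphi(0) = 0$, it equals $\iota^* \eta$. Integrating $\eta_0$ along the fibre of
\[
Y_c \times B\Pi \longto (V_c \times U) \backslash (T \times T) \; ,
\]
we get a linear form $J$ on $\Wedge^{d-1}(\BU \oplus \BU)$. Define
$\chi : T \times T \to T$ by $\chi(y,\varepsilon) := y \varepsilon^{-1}$.

\begin{Lem} \label{4C}
For any $\varphi \in \CS^0$, we have
\[
J = \pm \, \nu^{d\kappa} N(M_c) \, \zeta_c(\varphi) \cdot
\det \circ \Wedge^{d-1} \chi \; .
\]
\end{Lem}

\begin{Proof}
It suffices to evaluate both sides on the wedge of a basis of a sub-group
$\Delta \subset V_c \times U$ of rank $d-1$. Let $Y_\Delta$ be the pull-back of our
fibration to the torus $\Delta \backslash \Delta_\BR$. It is a closed oriented
manifold of dimension $2w-1$, and the value of $J$ is $I(0)$, where
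\[
I(s) := \int_{\BR_{>0} \times Y_\Delta} (t^d)^s \, \iota^* \Psi \; .
\]
By Lemma~\ref{4B}, this function is entire. The universal covering
$\widetilde{Y}_\Delta$ has coordinates
\[
(y,\varepsilon) \in \Delta_\BR \; , \quad \alpha \in F_\BR \; , \quad
\mu \in F_\BR^\kappa \; , \quad b \in F_\BR^\kappa \; .
\]
The fundamental group $\pi$ of $Y_\Delta$ is an extension of $\Delta$ by
$M_c \times (\nu\CO)^\kappa \times \Fa_c^\kappa$. It acts affinely on $\BV$, and
$f_{\gamma v} \circ \gamma = f_v$ for $\gamma \in \pi$. On
$\BR_{>0} \times \widetilde{Y}_\Delta$, the components of $f_v$ are
\begin{align*}
x''_2 & = t y \varepsilon^{-1} v''_2 \; , &
x''_1 & = t y^{-1} \varepsilon^{-1} (v''_1 - \alpha v''_2) \; , \\
x'_2 & = t y (v'_2 - \mu \varepsilon^{-1} v''_2) \; , &
x'_1 & = - t y^{-1} b + (\text{terms not involving } b) \; .
\end{align*}
If $\chi$ is not injective on $\Delta_\BR$, then $f_v$ is nowhere of maximal rank,
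and both sides of our formula vanish.

Otherwise, the four equations can be solved successively for
$(t,y,\varepsilon)$, $\alpha$, $\mu$ and $b$. Thus, for $v \in \Omega$, the map
$f_v$ is a diffeomorphism from $\BR_{>0} \times \widetilde{Y}_\Delta$ to $\Omega$.
Its orientation sign is $\pm \epsilon_\Delta$, where $\epsilon_\Delta$ is the sign of
$\det \circ \Wedge^{d-1} \chi$ on our basis. In particular, $\pi$ acts freely on
$\Omega$. The number of terms contributing to $\psi_t$ at a point is
$O(t^{-2w})$, so we may unfold the integral when the real part of $s$ is large.
Since $t^d = N(x''_2)/N(v''_2)$, we get
\[
I(s) = \pm \, \epsilon_\Delta \int_\Omega N(x''_2)^s \, \Phi \; \cdot
\sum_{v \in \pi \backslash \Omega} \tilde{\varphi}(v) N(v''_2)^{-s} \; .
\]
The integral over $\Omega$ is entire, and equals $1$ at $s=0$.

It remains to count orbits. The coordinate $a := v''_2$ is taken modulo
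$\chi(\Delta)$. Given $a$, the coordinate $v''_1$ is taken modulo $a M_c$; this
contributes $[\Fa_c : a M_c] \, \varphi_c(a)$. Given $v''$, the vector
$v' \in \Lambda^\kappa$ is taken modulo $(\Fa_c \times 0)^\kappa$ and
$(\nu\CO v'')^\kappa$; this leaves $[\Fb_c : \nu a \CO]^\kappa$ possibilities. The
sum is therefore equal to
\[
\frac{\nu^{d\kappa} N(M_c)}{N(\Fa_c) N(\Fb_c)^\kappa} \,
\vol \bigl( \chi(\Delta) \bigr) \, \zeta(\varphi_c,s-1-\kappa) \; .
\]
Now continue analytically to $s=0$.
\end{Proof}

\begin{Proofof}{Theorem~\ref{4A}}
By Lemma~\ref{4B} and Definitions~\ref{1C} and~\ref{3B}, the left hand side is
$\pm \, \nu^{-d\kappa} N(M_c)^{-1} J(u' \wedge u)$. Here, $u'$ is taken in the
exterior algebra of the first copy of $\BU$, and $u$ in that of the second. Apply
Lemma~\ref{4C}.
\end{Proofof}

Next, we determine which vectors
$\zeta(\varphi) := (\zeta_c(\varphi))_c \in \BC^\CC$ occur.

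\begin{Prop} \label{4D}
(i)~The vectors $\zeta(\varphi)$, $\varphi \in \CS^0$, span $\BC^\CC$. \\[0.1cm]
(ii)~Those for which in addition $\varphi(0)=0$ span $\BC^\CC$ if $\kappa > 0$, and
a sub-space of codimension at most one if $\kappa = 0$.
\end{Prop}

\begin{Proof}
We first show that $\zeta : \CS \otimes \BC \to \BC^\CC$ is surjective. Let
$\Lambda^*$ be the dual of $\Lambda$ under the $\SL_2(F)$-invariant pairing
$\langle z,v \rangle := \Tr(z_1 v_2 - z_2 v_1)$. The Fourier transform
\[
\hat{\varphi}(z) := \sum_{v \in F^2/\Lambda} \varphi(v)
\exp \bigl( 2\pi\sqrt{-1} \, \langle z,v \rangle \bigr)
\]
identifies $\CS \otimes \BC$ with the space of $\Gamma$-invariant periodic functions
on $\Lambda^*$. Its restriction to the line $F \times 0$ at $c$ is the Fourier
transform of $\varphi_c$. Hecke's functional equation (see \cite[\S 3]{DR}) gives
\[
\zeta_c(\varphi) = C_c \sum_{0 \ne (a,0) \in \Lambda^* \bmod V_c}
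\hat{\varphi}(a,0) \, N(a)^{-\kappa-2} \; ,
\]
for a constant $C_c \ne 0$ independent of $\varphi$. The series converges absolutely.

Fix a cusp $c_0$, and a non-zero vector $z_0 = (a_0,0) \in \Lambda^*$ on its line.
We claim that
\[
\bigcap_{e \ge 1} \, (\Gamma z_0 + e! \, \Lambda^*) = \Gamma z_0 \; .
\]
Let $\overline{\Gamma}$ be the closure of $\Gamma$ in the finite adelic points of
$\SL_2$ over $F$. It is compact and open, and meets $\SL_2(F)$ in $\Gamma$. An element
$z$ of the intersection can be written as $\gamma z_0$ with
$\gamma \in \overline{\Gamma}$, and as $g z_0$ with $g \in \SL_2(F)$. The stabilizer of
$z_0$ is the additive group, whose rational points are dense in its finite adelic
points. Hence $g^{-1}\gamma = g_1 \gamma_1$, where $g_1 \in \SL_2(F)$ and
$\gamma_1 \in \overline{\Gamma}$ both fix $z_0$. Then $g g_1$ belongs to $\Gamma$, and
maps $z_0$ to $z$. This proves the claim.

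Now let $\hat{\varphi}_e$ be the characteristic function of
$\Gamma z_0 + e! \, \Lambda^*$. By dominated convergence, $\zeta_c(\varphi_e)$ tends to
$0$ for $c \ne c_0$, and to $C_{c_0} N(a_0)^{-\kappa-2}$ for $c = c_0$. Sub-spaces of
$\BC^\CC$ being closed, $\zeta$ is surjective.

Finally, put $(\theta\varphi)(v) := \varphi(2v)$. The operator $\theta$ multiplies the
sum of the values by $2^{2d}$, preserves the value at $0$, and multiplies
$\zeta(\varphi)$ by $2^{-d\kappa}$. Applying $\theta - 2^{2d}$ proves (i). Applying
$(\theta - 1)(\theta - 2^{2d})$ proves (ii) for $\kappa > 0$. For $\kappa = 0$, part (ii)
follows from (i), since $\varphi(0)=0$ is a single linear condition.
\end{Proof}

\section{The equivariant Euler class}
\label{5}

In this section, $\kappa = 0$, so that $G = A$ and $\Pi = U$. We remove the condition
$\varphi(0) = 0$. \\

The group $U$ acts on the vector bundle
$p: \Ep := \bigoplus_\sigma L_\sigma \to \Xp$. By (E3), the zero section has a class
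$Th \in H^{2d}_{U,\Xp}(\Ep,d)$. Its pull-back $e \in H^{2d}_U(\Xp,d)$ along the zero
section is the \emph{equivariant Euler class}. By (E2), it has components
\[
e(u) \in H^{2d-i}_\CM \bigl( \Xp,\BQ(d) \bigr) \; , \quad u \in \Wedge^i \BU \; .
\]
Denote by $[\sigma]$ the character $\sigma$, considered as an element of
\[
\Hom(U,k^*) \otimes \BQ = H^1_\CM \bigl( k,\BQ(1) \bigr) \otimes H^1(U,\BQ) \; .
\]
This is the Kummer class which appeared as a holonomy in Section~\ref{2}.

\begin{Lem} \label{5A}
We have $e = \prod_\sigma \bigl( c_1(L_\sigma) \pm [\sigma]\bigr)$. In particular,
$e(u) = 0$ for $u \in \Wedge^i \BU$ and $i \ge 2$.
\end{Lem}

\begin{Proof}
By (E3), $Th$ is the product of the corresponding classes for the $L_\sigma$. Since
$\BZ(1) = \BG_m[-1]$, the group $H^2_U(\Xp,1)$ is the group of $U$-linearized line
bundles, tensored with $\BQ$, and the Euler class of a line bundle is its class in this
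group. Our linearization of $L_\sigma$ is the trivial one twisted by $\sigma$. This
gives the formula.

For $i \ge 2$, each term of $e(u)$ is thus divisible by a product of two elements of
$H^1_\CM(k,\BQ(1))$. Such a product lies in $K_2(k) \otimes \BQ$, which is zero
\cite{Ga}.
\end{Proof}

\begin{Prop} \label{5B}
Let $\varphi \in \CS^0$, $0 \le i \le d-1$, and $u \in \Wedge^i \BU$. There is a class
$\xi(u) \in H^{2d-i}_{\CM,D}(\Xp,\BQ(d))$ with the following properties. \\[0.1cm]
(i)~Its image in $H^{2d-i}_\CM(\Xp,\BQ(d))$ is $-\varphi(0) \, e(u)$. \\[0.1cm]
(ii)~For every cusp $c$, the image of its realization under $\beta_c$ is
\[
\pm \, N(M_c) \vol(V_c) \, \zeta_c(\varphi) \, u \; .
\]
\end{Prop}

\begin{Proof}
We may again assume that $\Gamma = \Gamma'$. Indeed, there is a toroidal compactification
for $\Gamma'$ mapping to $\Xp$, and the $L_\sigma$ are compatible with pull-back. The
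products $N(M_{c'}) \vol(V_{c'})$, for the cusps $c'$ above $c$, add up to
$[\Gamma:\Gamma'] N(M_c) \vol(V_c)$. Hence push-forward, divided by $[\Gamma:\Gamma']$,
preserves both properties.

We begin by specializing $\pol_\varphi$ to the normal bundle of the zero section. For a
smooth closed pair $(Y,Y')$, let $\Lk(Y,Y')$ be the cone of $C_{Y'}(Y) \to C(Y')$. It
receives a map from the cone of $C_{Y'}(Y) \to C(Y)$, which is naturally
quasi-isomorphic to $C(Y-Y')$. This map is a quasi-isomorphism when $Y'$ is the zero
section of a vector bundle $Y$. In general, let $(\mathcal{D}, Y' \times \BA^1)$ be the
deformation to the normal bundle. The restrictions of
$\Lk(\mathcal{D}, Y' \times \BA^1)$ to the fibres over $1$ and $0$ are
quasi-isomorphisms, by homotopy invariance and homotopy purity \cite[Sect.~3.2]{MV}. All
this is functorial. Applied to the zero section of $A$, after removing the non-zero
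sections of $S$, it yields a class
\[
z := \spe(\pol_\varphi) \in H^{2d-1}_U(E - X,d) \; ,
\]
whose boundary along $X$ is $\varphi(0)$. In the Betti realization, $\Lk$ computes the
cohomology of a punctured tubular neighbourhood. The realization of $z$ is therefore the
pull-back of $\pol_\varphi$ under the exponential map, on a small punctured ball bundle
in the Borel construction of $E(\BC)$.

The complement of $E - X$ in $\Ep$ is the union of the zero section $\Xp$ and of
$p^{-1}(D)$. These meet in codimension $d+1$. By (E3), Mayer--Vietoris and homotopy
invariance, the boundary of $z$ can be written uniquely as
\begin{equation} \label{bdry}
\partial z = \varphi(0) \, Th + p^* \xi \; , \qquad
\xi \in H^{2d}_{U,D}(\Xp,d) \; .
\end{equation}
Define $\xi(u)$ as the component of $\xi$ at $u$. The class $\partial z$ vanishes once we
forget supports. Restricting to the zero section gives (i).

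For (ii), we pass to the Betti realization. By (T3), the Borel construction of $\Ep$ over
$\CN_c \times BU$ is a flat bundle whose holonomy is diagonal and positive. The vectors with
positive real coordinates form a sub-bundle with contractible fibres. Choose a section
$s$ of it. It avoids the zero section, so pulling back (\ref{bdry}) gives
\[
\xi|_{\CN_c \times BU} = \partial (s^* z) \; .
\]
On $\partial_c \times BU$, the class $s^* z$ is represented by $\pm (\delta s)^* \eta$, for
small $\delta > 0$. Now the sections $\delta s$ lie in $F_\BR \times 0$, because the
complex coordinates of $E$ are $v_1 - \tau v_2$. Since $\Phi$ is supported in $\Omega$, the
term of $\eta$ indexed by $v=0$ vanishes along them. The sum of the other terms is smooth
and closed across the zero section, and restricts to $\eta_0$ there. Letting $\delta$ tend
to $0$, we see that $s^* z$ is represented by $\pm \eta_0$. Property (ii) follows from
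Lemma~\ref{4C} and formula~(\ref{rho}), which is valid for any class on $\partial_c$.
\end{Proof}

\begin{Cor} \label{5C}
For $2 \le i \le d-1$, the map
\[
(\rho_c)_c : H^{2d-1-i}_\CM \bigl( X,\BQ(d) \bigr) \longto
\bigoplus_{c \in \CC} \Wedge^i \BU
\]
is surjective.
\end{Cor}

\begin{Proof}
By Lemma~\ref{5A} and Proposition~\ref{5B}~(i), each $\xi(u)$ is the boundary of a motivic
class on $X$. Apply Propositions~\ref{5B}~(ii) and~\ref{4D}~(i).
\end{Proof}

\section{Beilinson's conjecture}
\label{6}

We can now say exactly which residues are those of motivic classes.

\begin{Thm} \label{6A}
Let $\kappa \ge 0$ and $0 \le j \le d-1$, and consider
\[
(\res_c)_c : H^{w+j}_\CM \bigl( A^\kappa,\BQ(w) \bigr) \longto
\bigoplus_{c \in \CC} \Hom \bigl( \Wedge^j \BU, \BQ \bigr) \; .
\]
(i)~If $\kappa > 0$ or $j \le d-3$, then this map is surjective. \\[0.1cm]
(ii)~If $\kappa = 0$ and $j \ge d-2$, then its image corresponds under (\ref{rho}) to the
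space of all families $(\rho_c)_c$ with sum zero.
\end{Thm}

\begin{Proof}
For $\kappa > 0$, combine Theorem~\ref{4A} and Proposition~\ref{4D}~(ii). For $\kappa = 0$
and $j \le d-3$, use Corollary~\ref{5C}. In the remaining cases, put $i := d-1-j$. By
Theorem~\ref{4A} and Proposition~\ref{4D}~(ii), the image has codimension at most
$\dim \Wedge^i \BU$. By Proposition~\ref{2C}, it is contained in the space of families with
sum zero, which has exactly this codimension.
\end{Proof}

To pass to arbitrary powers of $A$, we use a standard argument from invariant theory.
Embed $R$ into $\BC$, and write $\Inv_\BC$ and $\Mot_\BC$ for the complex spans.

\begin{Lem} \label{6B}
Let $g: \CR^q(A^m) \to \CR^{q'}(A^{m'})$ be a morphism of local systems. The map on
cohomology which it induces via (\ref{Leray}) respects $\Inv_\BC$ and $\Mot_\BC$.
\end{Lem}

\begin{Proof}
By the K\"unneth formula and Poincar\'e duality, $g$ is an $\SL_2(\BC)^d$-invariant class in
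the cohomology of a fibre of $A^{m+m'}$. This cohomology is the exterior algebra on
$\bigoplus_\sigma \BC^2 \otimes \BC^{m+m'}$. By the first fundamental theorem for $\SL_2$,
its invariants are generated by those of degree two, which form the space
$\bigoplus_\sigma \Sym^2 \BC^{m+m'}$. The pull-back of a relatively ample class under the
homomorphism $A^{m+m'} \to A$ given by $a \in \CO^{m+m'}$ is $(\sigma(a)^2)_\sigma$, up to
fixed non-zero factors. By Zariski density of $\CO^{m+m'}$, these classes span the invariants
of degree two.

Hence $g$ is the fibre-wise class of a complex linear combination of cycles on $A^{m+m'}$.
Such a cycle acts as a correspondence over $X$, on motivic cohomology and on its
realizations, and preserves $2r-n$. It respects the Leray filtration, and its effect on the
graded pieces is given by its fibre-wise class. It remains to compose on both sides with the
projectors of (\ref{Leray}), which are polynomials in $[2]^*$.
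\end{Proof}

Assumption~\ref{1A} is not needed in our main result.

\begin{Thm} \label{Main}
Let $Y = A^m$, $m \ge 0$, and let $n < 2r$. \\[0.1cm]
(i)~The cycle map
\[
H^n_\CM \bigl( Y,\BQ(r) \bigr) \longto
\Hom_{MHS} \bigl( \BQ(0), H^n(Y(\BC),\BQ(r)) \bigr)
\]
is surjective. \\[0.1cm]
(ii)~For every prime $\ell$, the image of $H^n_\CM(Y,\BQ(r)) \otimes \BQ_\ell$ in
$H^n(Y,\BQ_\ell(r))$ is the space of classes fixed by an open sub-group of the Galois group.
\end{Thm}

\begin{Proof}
Using pull-back and trace along a finite \'etale covering, we may shrink $\Gamma$, and
impose Assumption~\ref{1A}. We have to show that every $\omega \in \Inv^n_\BC(A^m)$ belongs to
$\Mot^n_\BC(A^m)$. Decompose each $\CR^q(A^m)$ into irreducible local systems. By
Lemma~\ref{6B}, we may assume that $\omega$ lies in a single summand $H^p(X(\BC),\CW)$. By
Lemma~\ref{2B}, it is determined by its restriction to the boundary.

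If $\CW$ is not parallel, then $\omega = 0$ by Lemma~\ref{1B}~(i). Otherwise, Lemma~\ref{6B}
allows us to assume that $m = \kappa$, and that $\CW$ is the summand $\CW_\kappa$ of
$\CR^{d\kappa}(A^\kappa)$. Since $X$ is not compact, we may assume $p \le 2d-1$.

Suppose that $p \ge d$. By Theorem~\ref{6A}, together with Proposition~\ref{2C} in the
exceptional cases, there is a class $\omega' \in \Mot_\BC$ with the same residues as $\omega$.
By Lemmas~\ref{6B} and~\ref{1D}, we may replace $\omega'$ by its projection to
$H^p(X(\BC),\CW_\kappa)$. Then $\omega - \omega'$ vanishes on the boundary, and so
$\omega = \omega'$.

Suppose that $p < d$, and that $\kappa > 0$ or $p \ge 2$. By Theorem~\ref{6A}~(i) and
Lemma~\ref{1D}, the map
\[
H^{2d-1-p} \bigl( X(\BC),\CW_\kappa \bigr) \longto
\bigoplus_c H^{2d-1-p}(\partial_c,\CW_\kappa)
\]
is surjective. By Stokes' theorem, the restriction of $\omega$ to the boundary is orthogonal to
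its image. Poincar\'e duality on the $\partial_c$ shows that this restriction is zero. Hence so
is $\omega$.

There remain the cases $\kappa = 0$ and $p \le 1$. But $\Inv^0(X) = 0$ for reasons of weight,
and $H^1(X) = 0$ since $d \ge 2$ \cite[Chap.~III]{F}.
\end{Proof}

\begin{Rem} \label{6C}
Under Assumption~\ref{1A}, the proof gives the dimensions for $Y = X$. Let $h$ be the number of
cusps. For $n < 2r$, non-zero Hodge or Tate classes occur only for $r=d$ and $n = d+j$,
$0 \le j \le d-1$. They form a space of dimension $h \binom{d-1}{j}$ if $j \le d-3$, and of
dimension $(h-1) \binom{d-1}{j}$ otherwise.
\end{Rem}

\section{Eisenstein series, and the extension of Caspar and Wildeshaus}
\label{7}

We keep Assumption~\ref{1A}. Over $\BQ$, the Eisenstein series of weight two are spanned by
logarithmic derivatives of modular units. Let us give the corresponding statement over $F$.
Recall that the forms of top degree on $A^\kappa$ with logarithmic poles at infinity are the
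Hilbert modular forms of parallel weight $\kappa+2$, and that the cusp forms are those which
extend to a smooth compactification \cite{AMRT,F}. The space of Eisenstein series is the
orthogonal complement of the cusp forms. It has dimension $h$.

\begin{Cor} \label{7A}
Suppose that $(d,\kappa) \ne (2,0)$. Then the space of Eisenstein series of weight $\kappa+2$
has a basis consisting of finite sums of forms
\[
d\log f_1 \wedge \ldots \wedge d\log f_w \; , \qquad
f_1,\ldots,f_w \in k(A^\kappa)^* \; ,
\]
which come from elements of $CH^w(A^\kappa,w)_\BQ$. For $(d,\kappa) = (2,0)$, the elements of
$CH^2(X,2)_\BQ$ span a hyperplane in the space of Eisenstein series.
\end{Cor}

\begin{Proof}
An element of $CH^w(A^\kappa,w)$ restricts to a sum of Milnor symbols at the generic point
\cite[Thm.~5.1]{MVW}. Its realization $\omega \in F^w H^w(A^\kappa,\BC)$ is the logarithmic
derivative of that sum. A cusp form $f$ defines a class in $F^w H^w_c(A^\kappa,\BC)$. Being a
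Hodge class, $\omega$ also lies in $\overline{F}{}^w$. Hence the Petersson product
$\int \bar{f} \wedge \omega$ is a class in $\overline{F}{}^{2w} H^{2w}_c(A^\kappa,\BC) = 0$.
Thus $\omega$ is an Eisenstein series. Now count dimensions, using Theorem~\ref{6A} with $j=0$.
\end{Proof}

Finally, let $d=2$, and denote the embeddings by $\sigma_1$ and $\sigma_2$. Each $D_c$ is a
polygon of projective lines, and $\beta_c : H_1(D_c) \to \BU$ is an isomorphism. Writing $D_m$
for the components of $D$, we have an exact sequence
\[
0 \longto \bigoplus_m k^* \otimes \BQ \longto H^3_{\CM,D} \bigl( \Xp,\BQ(2) \bigr)
\longto H_1(D) \longto 0 \; ,
\]
since the middle term is the group of families of rational functions on the $D_m$ whose
divisors cancel, tensored with $\BQ$. Forgetting supports gives a map
\[
\BE : H_1(D) \longto CH^2(\Xp,1)_\BQ \Big/ \sum_m \, [D_m] \cdot (k^* \otimes \BQ) \; .
\]
This is the extension of \cite[Sect.~6]{W}, written in terms of cycles. In \cite{Cs,W}, its
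intersections with the $c_1(L_\sigma)$ are computed for certain surfaces of full level. In our
situation, we can determine the cycle itself.

\begin{Cor} \label{7B}
There is a non-zero rational number $a$ such that
\[
\BE(\gamma) = a \, \bigl( c_1(L_{\sigma_1}) - c_1(L_{\sigma_2}) \bigr) \cdot
\sigma_1 \Bigl( \sum_c \beta_c(\gamma) \Bigr)
\]
for all $\gamma \in H_1(D)$. In particular, all classes in $CH^2(\Xp,1)_\BQ$ supported on $D$
are decomposable.
\end{Cor}

\begin{Proof}
By Theorem~\ref{6A}~(ii), any $\gamma$ with $\sum_c \beta_c(\gamma) = 0$ is the boundary of a
motivic class on $X$. Hence $\BE(\gamma) = 0$. As $\BU$ is a line, it remains to treat one
further element. Fix $0 \ne u \in \BU$. By Propositions~\ref{4D}~(i) and~\ref{5B}~(ii), there is
a $\varphi \in \CS^0$ such that $\sum_c \beta_c(\xi(u))$ is a non-zero multiple of $u$. We have
$\varphi(0) \ne 0$: otherwise, $\xi(u)$ would be the boundary of a motivic class of non-zero
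degree, contradicting Proposition~\ref{2C}. By Proposition~\ref{5B}~(i) and Lemma~\ref{5A}, the
image of $\xi(u)$ in $CH^2(\Xp,1)_\BQ$ is
\[
\pm \, \varphi(0) \bigl( c_1(L_{\sigma_2}) \cdot \sigma_1(u)
+ c_1(L_{\sigma_1}) \cdot \sigma_2(u) \bigr) \; .
\]
The formula follows, since $\sigma_2(u) = \sigma_1(u)^{-1}$ in $k^* \otimes \BQ$.
\end{Proof}

\end{document}
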